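\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,esint}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\begin{center}
{\Large Optimal stability of ovaloids among convex surfaces\\[5mm]}
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.85\textwidth}\small
We solve Cohn-Vossen's stability problem for ovaloids with the optimal rate. If the intrinsic distances of an arbitrary closed convex surface differ by at most $\eps$ from those of a given ovaloid, then the two surfaces are congruent up to an error $C\eps^{2/3}$. The exponent in Volkov's classical estimate is $1/24$. For $(1+\eps)$-bi-Lipschitz maps the error is $C\eps\log(1/\eps)$, and if the strain is measured in $L^p$ the estimate is linear. All three rates are attained for every ovaloid. The proof replaces rigidity by approximability with regular maps, following a recent idea of Conti, Dolzmann and M\"uller.
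\end{minipage}
\end{center}

Keywords: convex surfaces, Weyl problem, almost isometric maps, Monge--Amp\`ere equation

MSC codes: 53C45, 53C24, 52A15, 35J96

\tableofcontents

\section{Introduction}

The intrinsic metric of a closed convex surface in $\R^3$ determines the surface up to a rigid motion. Cohn-Vossen \cite{CV27} proved this for ovaloids, that is, for smooth closed surfaces of positive Gauss curvature, and Pogorelov \cite{Pog} removed all regularity assumptions. Cohn-Vossen also asked by how much the shape of an ovaloid can change when its metric changes by a given amount \cite{CV36}. The classical answer is due to Volkov \cite{Vol}. If a homeomorphism $f:S'\to S$ of closed convex surfaces changes intrinsic distances by at most $\eps$, then
\begin{equation}\label{eq:volkov}
 \bigl|\,|f(x)-f(y)|-|x-y|\,\bigr|\le C\eps^{1/24}\qquad\text{for all }x,y\in S',
\end{equation}
with $C$ depending on the diameters. As far as we know, the true order of magnitude has not been found for any ovaloid.

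Better estimates are available under stronger hypotheses. The solution of the Weyl problem \cite{Nir} gives linear estimates for perturbations of the metric which are small together with their second derivatives. The nonlinear Korn inequalities of \cite{CGM,AKM} contain the second fundamental form on the right-hand side, and the estimates on the sphere in \cite{LZ} contain the enclosed volume. If only the metric is controlled, then convexity cannot be dropped, by the Nash--Kuiper theorem \cite{Kui}.

A simple example shows where the difficulty lies. Cut off from an ovaloid a cap of height $t^2$. Its radius is of order $t$, and distances change by $O(t^3)$. The normal displacement $w$ is of order $t^2$ and its gradient is of order $t$. To leading order the metric changes by $2wh+dw\otimes dw$, where $h$ is the second fundamental form, and both terms have the same size. Convexity gives $|dw|^2\le C\|w\|_{L^\infty}$ and nothing better. Hence the quadratic term is not a small perturbation of the linear one, however close the two surfaces are.

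We overcome this with an idea of Conti, Dolzmann and M\"uller \cite{CDM26}. They use the Piola identity to show that an almost isometric map between manifolds of equal dimension nearly solves an elliptic system, and deduce that it is close to a map with universal regularity bounds. They then observe that such an approximation is all one needs to absorb the quadratic terms, so that Korn's inequality yields the rigidity estimate of \cite{FJM}. Here we carry this scheme over to codimension one, where the target surface is unknown and may be rough.

A closed convex surface is the boundary of a compact convex subset of $\R^3$ with nonempty interior. We write $d_S$ for the intrinsic distance of $S$ and $d_H$ for the Hausdorff distance. Rigid motions may reverse the orientation.

\begin{theorem}[Optimal uniform stability]\label{th:main}
For every ovaloid $S$ there is $C>0$ with the following property. Let $S'$ be a closed convex surface, $f:S'\to S$, and $\eps\in(0,1/2]$.
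\begin{enumerate}
\item[(i)] If $f(S')$ is $\eps$-dense in $S$ and $|d_S(f(x),f(y))-d_{S'}(x,y)|\le\eps$ for all $x,y$, then there is a rigid motion $I$ with
\[ \sup_{S'}|f-I|\le C\eps^{2/3}. \]
\item[(ii)] If $f$ is onto and $|d_S(f(x),f(y))-d_{S'}(x,y)|\le\eps\, d_{S'}(x,y)$ for all $x,y$, then there is a rigid motion $I$ with
\[ \sup_{S'}|f-I|\le C\eps\log(1/\eps). \]
\end{enumerate}
\end{theorem}

The logarithm disappears in $L^p$. Let $\nu$, $\nu'$ be the outer normals of $S$, $S'$, and let $\dist(df,SO(S',S))$ be the pointwise distance of $df$ from the orientation-preserving linear isometries between the tangent planes.

\begin{theorem}[Optimal $L^p$ stability]\label{th:Lp}
For every ovaloid $S$ and $p\in(1,\infty)$ there are $\delta_0,C>0$ with the following property. If $S'$ is a closed convex surface with $d_H(S,S')\le\delta_0$ and $f\in W^{1,p}(S';S)$, then there is a rigid motion $I(x)=Ox+b$ with
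\begin{equation}\label{eq:Lp}
 \|f-I\|_{L^p(S')}+\|\nu\circ f-O\nu'\|^2_{L^{2p}(S')}\le C\|\dist(df,SO(S',S))\|_{L^p(S')}.
\end{equation}
\end{theorem}

None of these rates can be improved, for any ovaloid (Proposition~\ref{prop:sharp}). Part (i) bounds the Hausdorff distance modulo rigid motions by the power $2/3$ of the Gromov--Hausdorff distance. The surface $S'$ may have edges and vertices, so the results apply in particular to the convex polyhedra that realize polyhedral approximations of the metric of $S$.

Our constants depend on $S$ and are not explicit, whereas \eqref{eq:volkov} is uniform over all convex surfaces of bounded diameter. We do not determine the best uniform exponent. It is at most $1/2$, as one sees by erecting a low pyramid on a face of a cube.

The proof splits the displacement into a tangential and a normal part. To the tangential part we apply the approximation theorem of \cite{CDM26}. For the normal part, the divergence structure of the Hessian determinant \cite{LP} takes over the role of the Piola identity. It shows that, at the critical scale $|w|^{1/2}$, the surface $S'$ is close to an entire convex solution of a Monge--Amp\`ere equation. Such solutions are quadratic polynomials, and this improves the bound on $|dw|^2$ by an arbitrarily small factor (Proposition~\ref{prop:local}). The combination of compactness and maximal functions is in the spirit of Caffarelli \cite{Caf}. Both quadratic terms can then be absorbed in the linear estimate for infinitesimal bendings. For Theorem~\ref{th:main} we first replace $f$ by a smooth map. This yields (ii), and (i) up to a logarithm. To remove the logarithm we show, using the X-ray transform, that points where $|dw|$ is large are sparse.

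Section~\ref{sec:prelim} collects the background. Section~\ref{sec:main} derives both theorems from three propositions, which are proved in Sections~\ref{sec:local}--\ref{sec:decay}. Section~\ref{sec:sharp} contains the examples.

\section{Preliminaries}\label{sec:prelim}

We fix an ovaloid $S=\partial K$ with metric $g$ and second fundamental form $h=dx\cdot d\nu>0$. The nearest-point projection onto $S$ is $\pi$, geodesic balls are $B_r(x)$, and discs in $\R^2$ centred at the origin are $B_r$. We write $\nabla$ for covariant derivatives, $D$ for derivatives in coordinates, and $\|\cdot\|_p$ for the norm of $L^p(S)$. Constants may depend on $S$ and on the exponents.

\begin{lemma}\label{lem:graph}
If $S'=\partial K'$ is a closed convex surface and $\delta:=d_H(S,S')$ is small, then $S'=W(S)$, where $W=\id+w\nu$, $w$ is Lipschitz, and
\begin{equation}\label{eq:graph}
 |w|\le\delta,\qquad |dw|^2\le C\delta .
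\end{equation}
If $S'$ is smooth, then so is $w$, and in normal coordinates $y$ at any $x_0\in S$
\begin{equation}\label{eq:semi}
 D^2w\le h(x_0)+C(|y|+|w|+|dw|)\Id .
\end{equation}
\end{lemma}
\begin{proof}
Let $r_0>0$ be such that $K$ contains the ball of radius $r_0$ centred at $x-r_0\nu(x)$ for all $x\in S$. Let $\nu'$ be an outer normal at $x'\in S'$ and $x=\pi(x')$. The point $x-r_0\nu+r_0\nu'$ lies in $K$, hence within $\delta$ of $K'$. This gives $r_0(1-\nu\cdot\nu')\le2\delta$. Each segment $\{x+t\nu(x):|t|\le2\delta\}$ joins the interior of $K'$ to its exterior, so it meets $S'$ exactly once. Thus $S'$ is a Lipschitz graph, with normal parallel to $n:=\nu-(\Id+w\,d\nu)^{-1}\nabla w$, and \eqref{eq:graph} follows. In the smooth case convexity means
\[ 0\ge n\cdot\nabla^2W=\nabla^2w-h+O(|w|+|dw|^2), \]
which implies \eqref{eq:semi}.
\end{proof}

The metric of $S'$, pulled back by $W$, is
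\begin{equation}\label{eq:gprime}
 g'=g+2wh+w^2\,d\nu\cdot d\nu+dw\otimes dw .
\end{equation}
We denote the distance functions of $g$ and $g'$ by $d_g$ and $d_{g'}$. One can approximate $S'$ by smooth convex surfaces. Then $w_k\to w$ uniformly and $dw_k\to dw$ almost everywhere, and $d_{g_k'}\to d_{g'}$ uniformly by Alexandrov's convergence theorem \cite{Ale}.

For a tangent field $V$ and a function $w$, the linearized strain of $V-w\nu$ is
\[ L=L(V,w):=2\sym\nabla V-2wh . \]
By the infinitesimal rigidity of ovaloids \cite{Bla}, a smooth pair satisfies $L=0$ only if $V-w\nu$ is an infinitesimal rigid motion. Let $\Pi$ be the $L^2(S)$-orthogonal projection onto the space of these motions.

\begin{lemma}\label{lem:linear}
For $p\in(1,\infty)$ one has
\begin{equation}\label{eq:korn}
 \|V\|_{W^{1,p}}+\|w\|_p\le C\|L\|_p+C|\Pi(V-w\nu)| .
\end{equation}
Moreover, $w=TL+w_0$, where $T$ is a fixed pseudodifferential operator of order zero and $w_0$ lies in a fixed finite-dimensional space of smooth functions.
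\end{lemma}
\begin{proof}
Let $P$ be the pointwise projection onto the symmetric tensors orthogonal to $h$. The operator $V\mapsto 2P\sym\nabla V=PL$ acts between bundles of rank two. It is elliptic, because a nonzero tensor $\sym(a\otimes\xi)$ is not a multiple of a definite form. Hence $V=T_1L+V_0$, with $T_1$ of order $-1$ and $V_0$ a smooth element of the kernel. We recover $w$ from $2|h|^2w=\langle2\sym\nabla V-L,h\rangle$, which gives $w=TL+w_0$ with $L(V_0,w_0)=0$. Therefore $V_0-w_0\nu$ is an infinitesimal rigid motion, and its size is at most $C|\Pi(V-w\nu)|+C\|L\|_p$.
\end{proof}

We use the standard facts \cite{Ste} that $T$ is bounded on $L^p$ and from $L^\infty$ to $BMO$. We also use that if $\psi$ is a smooth bump of unit mass at scale $\rho$ around $x_0$, then
\begin{equation}\label{eq:kernel}
 |\nabla^kT^*\psi|\le C(\rho+d_g(\cdot,x_0))^{-2-k},\qquad k=0,1 .
\end{equation}

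The next statement is Theorem~1.1 of \cite{CDM26}, with domain and target equal to $S$ and with $m=4$. For maps of a closed manifold to itself see also the earlier paper \cite{CDM24}.

\begin{theorem}\label{th:CDM}
Let $q\in(1,\infty)$. For every $\phi\in W^{1,q}(S;S)$ there is $\hat\phi\in C^1(S;S)$ with
\[ \|\phi-\hat\phi\|_{W^{1,q}}\le C\|\dist(d\phi,SO(S,S))\|_q,\qquad \|\hat\phi\|_{W^{2,4}}\le C . \]
\end{theorem}

Given a Lipschitz map $\phi:S\to S$, we shall always write
\[ v:=\phi-\id=V+v_\nu\nu,\qquad E:=\phi^*g-g', \]
with $V$ tangential. Since $\phi$ takes values in $S$, we have $|v_\nu|\le C|v|^2$. Also $dv_\nu=(\nu-\nu\circ\phi)\cdot d\phi+v\cdot d\nu$, and here the terms linear in $v$ cancel, so that $|dv_\nu|\le C|v|(|v|+|dv|)$. Comparing $\phi^*g=g+2\sym\nabla V+2v_\nu h+dv\cdot dv$ with \eqref{eq:gprime} we obtain the basic identity
\begin{equation}\label{eq:basic}
 L=dw\otimes dw+G,\qquad G=E+Q,\qquad |Q|\le C(w^2+|v|^2+|dv|^2).
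\end{equation}

The term with $\Pi$ in \eqref{eq:korn} is handled by choosing the position of $S'$. Moving $S'$ by a rigid motion $I$ means replacing $(S',f)$ by $(I(S'),f\circ I^{-1})$.

\begin{lemma}\label{lem:position}
Let $f:S'\to S$ be measurable and $d_H(S,S')+\|f-\id\|_{L^2(S')}\le\delta$, with $\delta$ small. After moving $S'$ by a rigid motion within $C\delta$ of the identity, one has for every Lipschitz $\phi:S\to S$
\begin{equation}\label{eq:position}
 |\Pi(v-w\nu)|\le C\delta\|v-w\nu\|_1+C\|\phi-f\circ W\|_1 .
\end{equation}
\end{lemma}
\begin{proof}
Choose $I$ to minimize $\|f-I\|_{L^2(S')}$. Then $\|I-\id\|_{L^2(S')}\le2\delta$, so $I$ is within $C\delta$ of the identity. In the new position $\int_{S'}(f-\id)\cdot Z=0$ for all infinitesimal rigid motions $Z$. We pull this back by $W$, whose Jacobian is $1+O(\delta)$, and use $f\circ W-W=v-w\nu+(f\circ W-\phi)$.
\end{proof}

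Finally, for a symmetric matrix field on $\R^2$ let $\inc A:=\partial_{22}A_{11}+\partial_{11}A_{22}-2\partial_{12}A_{12}$. This operator vanishes on symmetric gradients. If $H$ is a constant symmetric matrix and $u(z)=\frac12Hz\cdot z-\omega(z)$ is smooth, then
\begin{equation}\label{eq:inc}
 \inc(2\omega H+D\omega\otimes D\omega)=-2(\det D^2u-\det H).
\end{equation}
By mollification the same holds in distributions for every convex $u$, with $\det D^2u$ the Monge--Amp\`ere measure.

\section{Proof of the main theorems}\label{sec:main}

The first ingredient gains a small factor in the bound for $dw$. It is proved in Section~\ref{sec:local}.

\begin{proposition}\label{prop:local}
For every $\theta>0$ there is $\eta\in(0,1)$ with the following property. Let $S'$ be smooth and convex with $d_H(S,S')\le\eta$, let $V$ be a Lipschitz tangent field, and set $G:=L(V,w)-dw\otimes dw$. Assume that $x\in S$, $0<r\le\eta^2$ and $c\in\R$ satisfy, for all $t\in[1,1/\eta]$,
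\begin{equation}\label{eq:localhyp}
 \fint_{B_{tr}(x)}|w-c|\le t^{1/2}r^2,\qquad
 \fint_{B_{tr}(x)}|G|\le\eta r^2,\qquad
 |c|+\fint_{B_{tr}(x)}|V|\le\eta r .
\end{equation}
Then $|dw(x)|\le\theta r$.
\end{proposition}

\subsection{Stability in $L^p$}

For $\phi:S\to S$ let $e_\phi$ be the pointwise distance of $d\phi$ from the orientation-preserving linear isometries from $g'$ to $g$. The absorption argument in the next proof is modelled on \cite[Sect.~7.1]{CDM26}.

\begin{proposition}\label{prop:core}
Given $p\in(1,\infty)$ and $\Lambda>0$ there are $\delta,C>0$ such that the following holds. If $S'$ is smooth and convex, $\phi:S\to S$ is $\Lambda$-Lipschitz, and $d_H(S,S')+\|v\|_1+\|e_\phi\|_p\le\delta$, then
\[ \|v\|_{W^{1,p}}+\|w\|_p+\|dw\|_{2p}^2\le C\|e_\phi\|_p+C|\Pi(v-w\nu)| . \]
\end{proposition}
\begin{proof}
We set $\eps:=\|e_\phi\|_p$, $a:=|v|+|dv|$, and
\[ X:=\|v\|_{W^{1,p}}+\|w\|_p,\qquad Y:=\|dw\|_{2p}^2,\qquad N:=\|a\|_{2p}^2 . \]
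By $o(1)$ we denote quantities which tend to zero with $\delta$.

\emph{Step 1: The tangential part.}
By \eqref{eq:gprime}, $\dist(d\phi,SO(S,S))\le C(e_\phi+|w|+|dw|^2)$. Since $e_\phi$ is bounded, \eqref{eq:graph} gives
\[ \|\dist(d\phi,SO(S,S))\|_{2p}^2\le C\eps+C\delta(X+Y)=o(1). \]
Let $\hat\phi$ be given by Theorem~\ref{th:CDM} with $q=2p$. It is bounded in $W^{2,4}$ and $\|\hat\phi-\id\|_1=o(1)$. By compactness of the embedding into $C^1$, we get $\vartheta:=\||\hat\phi-\id|+|d\hat\phi-d\,\id|\|_\infty=o(1)$. With $b:=|\phi-\hat\phi|+|d\phi-d\hat\phi|$ we have $a\le\vartheta+b$, and hence $a^2\le2\vartheta a+4b^2$. Together with \eqref{eq:basic} and $|E|\le Ce_\phi$ this shows
\begin{equation}\label{eq:tang}
 N+\|G\|_p\le o(1)(X+Y)+C\eps .
\end{equation}

\emph{Step 2: The normal part.}
Fix $\theta>0$ and take $\eta$ from Proposition~\ref{prop:local}. Let $M$ be the maximal operator on $S$ and define
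\[ r(x)^2:=Mw(x)+\eta^{-1}MG(x)+\eta^{-2}(MV(x))^2 . \]
If $r(x)=0$ then $w\equiv0$. If $0<r(x)\le\eta^2$, then \eqref{eq:localhyp} holds with $c=0$, and $|dw(x)|\le\theta r(x)$. If $r(x)>\eta^2$, the same bound follows from \eqref{eq:graph} for small $\delta$. The maximal theorem yields
\begin{equation}\label{eq:norm}
 Y\le C\theta^2X+C_\theta(\|G\|_p+N).
\end{equation}

\emph{Step 3: Conclusion.}
By \eqref{eq:korn}, \eqref{eq:basic} and the bounds on $v_\nu$,
\[ X\le C\bigl(Y+\|G\|_p+N+|\Pi(v-w\nu)|\bigr). \]
Inserting \eqref{eq:norm} and \eqref{eq:tang} we find
\[ X+Y\le(C\theta^2+C_\theta\,o(1))(X+Y)+C_\theta\eps+C|\Pi(v-w\nu)| . \]
It remains to choose first $\theta$ and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Lp}]
Let $\eps$ be the norm on the right of \eqref{eq:Lp}. The left-hand side is bounded for $I=\id$, so we may assume that $\eps$ is small. We may also assume that $S'$ is smooth: approximate $S'$, keep $f\circ W$ fixed, and pass to the limit by dominated convergence.

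We claim that after moving $S'$ the quantity $d_H(S,S')+\|f-\id\|_{L^2(S')}$ is as small as we wish, if $\eps+\delta_0$ is small. Consider a sequence with $\eps+\delta_0\to0$. Then $\dist(d(f\circ W),SO(S,S))\to0$ in $L^p$. By Theorem~\ref{th:CDM}, a subsequence of the maps $f\circ W$ converges in measure to an orientation-preserving local isometry of $S$ of class $C^1$. Since $S$ is a sphere, this is a global isometry. By Cohn-Vossen's theorem it is the restriction of a rigid motion, which proves the claim. We then apply Lemma~\ref{lem:position}.

Lipschitz truncation \cite[Prop.~A.1]{FJM}, used in charts, gives a map $S\to\R^3$ with a universal Lipschitz constant which equals $f\circ W$ outside a set of area $C\eps^p$. For small $\eps$ its values are uniformly close to $S$. Composing it with $\pi$ we obtain $\phi:S\to S$ with $\|\phi-f\circ W\|_{W^{1,p}}+\|e_\phi\|_p\le C\eps$. Proposition~\ref{prop:core} and \eqref{eq:position} now give $\|v\|_{W^{1,p}}+\|w\|_p+\|dw\|_{2p}^2\le C\eps$. Since
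\[ |f\circ W-W|\le|f\circ W-\id|+|w|,\qquad |\nu\circ f\circ W-\nu'\circ W|^2\le C|f\circ W-\id|+C|dw|^2, \]
we obtain \eqref{eq:Lp} with $I=\id$.
\end{proof}

\subsection{Uniform stability}

We need two more ingredients. The first replaces a possibly discontinuous almost isometry by a regular map, and is proved in Section~\ref{sec:smooth}. Here $\nabla d\phi$ is the intrinsic Hessian of a map from $S$ to $S$.

\begin{proposition}\label{prop:smooth}
Let $S'$ be smooth and convex, let $\rho>0$, and assume that $\mu:=\rho+\|w\|_\infty+\|dw\|_\infty$ is small. Let $F:S\to S$ be measurable with
\begin{equation}\label{eq:H}
 |d_g(F(x),F(y))-d_{g'}(x,y)|\le\rho^3+\rho^2d_{g'}(x,y)\qquad\text{for all }x,y .
\end{equation}
Then there is a smooth map $\phi:S\to S$ such that
\begin{gather}
 \rho^{-1}|\phi-F|+|E|+\rho|\nabla d\phi|\le C\mu^2,\label{eq:smooth1}\\
 \fint_{B_r(x)}|E|\le C\rho\mu\qquad\text{for all }x\in S,\ r\ge\mu .\label{eq:smooth2}
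\end{gather}
\end{proposition}

The second is needed only for part (i), and is proved in Section~\ref{sec:decay}.

\begin{proposition}\label{prop:decay}
Let $S'$ be smooth and convex and let $\phi$ be a diffeomorphism of $S$. Assume that, for some $C_0$ and a sufficiently small $\rho$,
\begin{gather}
 |dw|+|\nabla d\phi|\le C_0\rho,\qquad |v|+|E|+|dv|^{4/3}\le C_0\rho^2,\label{eq:D1}\\
 |w|\le C_0\rho^2\log(1/\rho),\qquad |w(x)-w(y)|\le C_0\rho^2\log(2+d_g(x,y)/\rho),\label{eq:D2}\\
 |d_g(\phi(x),\phi(y))-d_{g'}(x,y)|\le C_0\rho^3 .\label{eq:D3}
\end{gather}
Let $1\le R\le\rho^{-1/5}$, and let $\Theta$ be a symmetric tensor field supported in a ball of radius $R\rho$, with $|\Theta|+R\rho|\nabla\Theta|\le1$. Then
\[ \Bigl|\int_S\langle L,\Theta\rangle\Bigr|\le C\rho^2R^{-1/5}(R\rho)^2, \]
with $C$ depending on $S$ and $C_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
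The diameter of $S'$ is bounded, so we may assume that $\eps$ is small.

\emph{Step 1: Reductions.}
For any $\delta>0$ and sufficiently small $\eps$, we can move $S'$ so that
\[ d_H(S,S')+\sup|f-\id|\le\delta . \]
Indeed, consider a sequence with $\eps\to0$. After translations, a subsequence of the convex bodies converges. Their boundaries converge intrinsically to the boundary of the limit, which in the degenerate cases is a doubly covered planar set, a segment or a point \cite{Ale}. This limit is isometric to $S$, so it is not degenerate, and by Pogorelov's theorem we may take it to be $S$. A subsequence of the maps $f\circ W$ then converges uniformly to an isometry of $S$, which is the restriction of a rigid motion.

In case (i) we split $S'$ into finitely many Borel sets of intrinsic diameter at most $\eps$, and replace $f$ on each of them by one of its values there. This changes $f$ by at most $2\eps$ and makes it measurable. In both cases we then replace $S'$ by a smooth convex surface, keeping $f\circ W$ fixed and changing $w$ and $d_{g'}$ by at most $\eps^2$. Finally we apply Lemma~\ref{lem:position}. The map $F:=f\circ W$ now satisfies \eqref{eq:H}, with $\rho:=(4\eps)^{1/3}$ in case (i) and $\rho:=\eps^{1/2}$ in case (ii). In case (i) the last term in \eqref{eq:H} is absent. We have to estimate $|F-W|$.

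\emph{Step 2: Estimates in terms of $\mu$.}
Let $\mu$ and $\phi$ be as in Proposition~\ref{prop:smooth}; note that $\mu\le\rho+C\delta^{1/2}$. The map $\phi$ is an immersion which is uniformly close to the identity. Hence it is an orientation-preserving diffeomorphism, and $e_\phi\le C|E|\le C\mu^2$. Proposition~\ref{prop:core} with $p=12$ and \eqref{eq:position} give
\begin{equation}\label{eq:twelve}
 \|v\|_{W^{1,12}}+\|w\|_{12}\le C\mu^2 .
\end{equation}
In particular $\|v\|_\infty\le C\mu^2$ and $\|Q\|_6\le C\mu^4$. Averaging over balls of radius $\mu$ and using $|dw|\le\mu$, we also get $\|w\|_\infty\le C\mu^{3/2}$.

By Lemma~\ref{lem:linear} and \eqref{eq:basic},
\[ w=T(dw\otimes dw+E)+w_0+TQ . \]
Here $\|w_0\|_{C^1}\le C\mu^2$ by \eqref{eq:twelve}, and the first term is bounded by $C\mu^2$ in $BMO$. By H\"older's inequality, the averages of $|Q|$ and $|TQ|$ over balls of radius at least $\mu$ do not exceed $C\mu^3$. Therefore, for $r\ge\mu$, $t\ge1$ and $c:=\fint_{B_r(x)}w$,
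\begin{equation}\label{eq:bmo}
 \fint_{B_{tr}(x)}|w-c|\le C_1\mu^2(1+\log t),\qquad \fint_{B_{tr}(x)}|G|\le C\rho\mu+C\mu^3,
\end{equation}
where we used \eqref{eq:smooth2} in the second estimate.

\emph{Step 3: We show that $\mu\le C\rho$.}
Let $A:=1+(2C_1)^{1/2}$, $r:=A\mu$ and $\theta:=1/(4A)$, and take $\eta$ from Proposition~\ref{prop:local}. Suppose that $\rho\le\kappa\mu$. If $\kappa$ and $\delta$ are small in terms of $\eta$, then Step~2 shows that \eqref{eq:localhyp} holds at every $x\in S$. Hence $\|dw\|_\infty\le\mu/4$, and
\[ \mu\le\kappa\mu+C\mu^{3/2}+\mu/4, \]
which is impossible for small $\kappa$ and $\delta$.

\emph{Step 4: Proof of (ii).}
We use \eqref{eq:bmo} with $r=\mu$. Since $|dw|\le\mu$ we have $|w(x)-c|\le C\mu^2$, and therefore
\[ \Bigl|w(x)-\fint_{B_{t\mu}(x)}w\Bigr|\le C\rho^2(1+\log t). \]
Choosing $t\mu$ equal to the diameter of $S$ and using \eqref{eq:twelve} gives the first bound in \eqref{eq:D2}. Choosing $t\mu=\mu+d_g(x,y)$ and comparing the two averages by \eqref{eq:bmo} gives the second. Since
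\begin{equation}\label{eq:final}
 |F-W|\le|F-\phi|+|v|+|w|\le C\rho^2+|w|,
\end{equation}
assertion (ii) follows.

\emph{Step 5: Proof of (i).}
The second derivatives of $v$ are bounded by \eqref{eq:smooth1}. Interpolation with \eqref{eq:twelve} gives $|dv|\le C\rho^{12/7}$, so \eqref{eq:D1} holds. Condition \eqref{eq:D3} follows from $|\phi-F|\le C\rho^3$.

Fix $x_0\in S$ and a smooth bump $\psi$ of unit mass supported in $B_\rho(x_0)$. Since $|dw|\le C\rho$,
\[ w(x_0)=\int_Sw\psi+O(\rho^2)=\int_S\langle L,T^*\psi\rangle+O(\rho^2). \]
Let $R_*:=\rho^{-1/5}$. We split $T^*\psi$ by a smooth partition of unity into pieces supported where $\rho+d_g(\cdot,x_0)$ is comparable to $2^j\rho$, for $2^j\le R_*/4$, and pieces supported in balls of radius $R_*\rho$ which cover the rest of $S$ with bounded overlap. By \eqref{eq:kernel} and Proposition~\ref{prop:decay},
\[ |w(x_0)|\le C\rho^2\Bigl(1+\sum_{j\ge0}2^{-j/5}+R_*^{-1/5}\log(1/\rho)\Bigr)\le C\rho^2 . \]
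With \eqref{eq:final} this proves (i).
\end{proof}

\section{Local approximation by solutions of the Monge--Amp\`ere equation}\label{sec:local}

We use J\"orgens' theorem \cite{Jor} in its version for Alexandrov solutions \cite{Fig}: a convex function on $\R^2$ whose Monge--Amp\`ere measure is a positive constant multiple of Lebesgue measure is a quadratic polynomial.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that the assertion fails for some $\theta$ and a sequence $\eta_j\to0$. We may assume $x_j\to x$. In normal coordinates at $x_j$ we set
\[ \omega_j(z):=r_j^{-2}\bigl(w_j(r_jz)-c_j\bigr), \]
so that $|D\omega_j(0)|>\theta$. We may also assume that the matrices $h(x_j)$ converge to a positive definite matrix $H$.

By \eqref{eq:graph} and \eqref{eq:semi} there are matrices $H_j\to H$ such that $u_j(z):=\frac12H_jz\cdot z-\omega_j(z)$ is convex on $B_{1/\eta_j}$. By \eqref{eq:localhyp} these functions are bounded in $L^1_{\rm loc}(\R^2)$. Hence a subsequence converges locally uniformly to a convex function $u(z)=\frac12Hz\cdot z-\omega(z)$. The gradients are locally bounded and converge at each point where $u$ is differentiable. In the limit,
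\begin{equation}\label{eq:growth}
 \fint_{B_t}|\omega|\le t^{1/2}\qquad\text{for all }t\ge1 .
\end{equation}

We regard $V_j$ as a one-form and write $\Gamma$ for the Christoffel symbols. The definition of $G_j$ reads, at the point $y=r_jz$,
\[
\begin{split}
 2\omega_jh+D\omega_j\otimes D\omega_j={}&2r_j^{-2}\bigl(\sym DV_j-c_jh(x_j)\bigr)\\
 &-r_j^{-2}\bigl(2\Gamma V_j+2c_j(h-h(x_j))+G_j\bigr).
\end{split}
\]
The first term on the right is a symmetric gradient in $z$. The second tends to zero in $L^1_{\rm loc}$ by \eqref{eq:localhyp}, because $|\Gamma|+|h-h(x_j)|\le Cr_j|z|$. We apply $\inc$ and pass to the limit. By \eqref{eq:inc}, $\det D^2u=\det H$ on $\R^2$.

J\"orgens' theorem shows that $\omega$ is a polynomial, and by \eqref{eq:growth} it is constant. In particular $u$ is differentiable at the origin and $D\omega_j(0)\to0$. This is a contradiction.
\end{proof}

\section{Construction of a regular approximation}\label{sec:smooth}

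We mollify $F$ at scale $\rho$. The comparison with linear isometries in Step~1 goes back to John \cite{Joh}. Estimating the metric of a mollified map is also the starting point of \cite{CDS}.

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
\emph{Step 1: Local comparison with an isometry.}
Fix $x_0\in S$, use normal coordinates at $x_0$, and set
\[ \alpha=\alpha(x_0):=\mu\bigl(\rho+\osc_{B_{20\rho}}Dw\bigr),\qquad\text{so that}\qquad\rho^2\le\alpha\le C\mu^2 . \]
By \eqref{eq:gprime}, $|g'-g'(0)|\le C\alpha$ on $B_{20\rho}$. Thus on $B_{4\rho}$ the distance $d_{g'}$ differs by at most $C\alpha\rho$ from that of the constant metric $g'(0)$. Let $\tilde F$ represent $F$ in normal coordinates at $x_0$ and $F(x_0)$. On balls of radius $C\rho$ the distance $d_g$ is Euclidean up to $C\rho^3$. By \eqref{eq:H} and polarization,
\[ |\tilde F(y)\cdot\tilde F(y')-g'(0)(y,y')|\le C\alpha\rho^2\qquad\text{for }y,y'\in B_{4\rho}. \]
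Let $b_1,b_2$ be orthonormal for $g'(0)$. The vectors $\tilde F(\rho b_i)/\rho$ are within $C\alpha$ of an orthonormal basis $a_1,a_2$. Define a linear map by $Ab_i=a_i$. Taking $y'=\rho b_i$ above gives $|\tilde F(y)-Ay|\le C\alpha\rho$. Hence the map $a:=\exp_{F(x_0)}\circ A\circ\exp_{x_0}^{-1}$, which is smooth with uniform bounds, satisfies
\begin{equation}\label{eq:a}
 |F-a|\le C\alpha\rho\ \text{ on }B_{4\rho}(x_0),\qquad a^*g(x_0)=g'(x_0),\qquad \nabla da(x_0)=0 .
\end{equation}

\emph{Step 2: Mollification.}
Let $\chi_\rho$ be a radial mollifier at scale $\rho$. Viewing $F$ as a map into $\R^3$, define
\[ \mathcal MF(x):=\int_{T_xS}F(\exp_x\xi)\chi_\rho(\xi)\,d\xi,\qquad\phi:=\pi\circ\mathcal MF . \]
Since $\chi_\rho$ is even, $\mathcal Ma-a=O(\rho^2)$ in $C^2$ near $x_0$. By \eqref{eq:a}, $|\nabla^k\mathcal M(F-a)|(x_0)\le C\alpha\rho^{1-k}$ for $k=0,1,2$. As $a=\pi\circ a$, we conclude that at $x_0$
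\[ |d\phi-da|\le C\alpha,\qquad|\nabla d\phi|\le C\alpha/\rho,\qquad|E|\le C\alpha . \]
Moreover, $a(\exp_{x_0}\xi)=F(x_0)+A\xi-\frac12h(A\xi,A\xi)\nu+O(\rho^3)$ for $|\xi|\le\rho$, with $h$ and $\nu$ taken at $F(x_0)$. The linear term has mean zero and the quadratic term is removed by $\pi$. Hence $|\phi-F|(x_0)\le C\alpha\rho$. This proves \eqref{eq:smooth1}.

\emph{Step 3: The averaged estimate.}
By a covering argument it suffices to prove \eqref{eq:smooth2} for $r=\mu$. We work in normal coordinates at $x$; passing between the charts changes the oscillation of $Dw$ by at most $C\rho$. By \eqref{eq:semi} the function $u:=C|y|^2-w$ is convex. For a convex function in the plane,
\[ \osc_{B_s(y)}Du\le\frac Cs\int_{B_{3s}(y)}\Delta u . \]
Indeed, after subtracting the tangent plane at $y$ one has $0\le u\le3s\,\partial_ru$ on $\partial B_{3s}(y)$. Then $s\sup_{B_s(y)}|Du|$ is bounded by a constant times $\sup_{B_{2s}(y)}u$, which in turn is controlled by the mean of $u$ over $\partial B_{3s}(y)$.

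We take $s=C\rho$ and average over $y\in B_\mu$. Since $|Du|\le C\mu$ on $B_{C\mu}$, we have $\int_{B_{C\mu}}\Delta u\le C\mu^2$. Thus the mean oscillation is at most $C\rho$, and $\fint_{B_\mu(x)}\alpha\le C\rho\mu$.
\end{proof}

\section{Decay estimate for the linearized strain}\label{sec:decay}

Condition \eqref{eq:D3} says that errors in the metric do not accumulate along long segments. We exploit this through the Fourier representation of the X-ray transform of tensor fields, see \cite{Sha}.

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $R_*:=\rho^{-1/5}$. We use normal coordinates $y=\rho z$ at the centre $x_0$ of the ball, for $z\in B_{40R_*}$, and set $\omega(z):=\rho^{-2}w(\rho z)$. Then $|D\omega|\le C$. By \eqref{eq:semi} there is a matrix $H=h(x_0)+O(\rho R_*)$ such that $u(z):=\frac12Hz\cdot z-\omega(z)$ is convex.

\emph{Step 1: Distances are given by integrals over segments.}
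Consider on $B_{40R_*}$ a metric
\[ k=\Id+\rho^2(P+D\omega\otimes D\omega),\qquad|P|+|DP|\le CR_*^2 . \]
For $z,z'\in B_{10R_*}$ write $z'-z=\ell\tau$ with $|\tau|=1$, and let $J:=\int_{[z,z']}(P+D\omega\otimes D\omega)(\tau,\tau)$. We claim that
\begin{equation}\label{eq:lines}
 d_k(z,z')=\ell+\tfrac12\rho^2J+O(\rho^2).
\end{equation}
Let $\gamma(t)=z+t\tau+\beta(t)$, $t\in[0,\ell]$, be a shortest curve parametrized with constant speed. Comparison with the segment gives
\[ \frac{d_k^2}{\ell}=\ell+\int_0^\ell|\dot\beta|^2+\rho^2\int_0^\ell\bigl(P(\gamma)(\dot\gamma,\dot\gamma)+\dot a^2\bigr)\le\ell+\rho^2J,\qquad a:=\omega\circ\gamma . \]
Hence $\sup|\beta|\le\int|\dot\beta|\le C\rho R_*\ell$. Therefore the integral of $P$ along $\gamma$ differs from the one along the segment by at most $C\rho R_*^4\ell$. The function $b(t):=\omega(z+t\tau)$ has $|\dot b|\le C$ and $\ddot b\le C$, so that $\int|\ddot b|\le CR_*$. Since $a=b$ at the endpoints,
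\[ \int\dot a^2\ge\int\dot b^2-2\int\ddot b\,(a-b)\ge\int\dot b^2-C\rho R_*^2\ell . \]
Thus $d_k^2=\ell^2+\rho^2\ell J+O(\rho^3R_*^4\ell^2)$. Since $|J|\le CR_*^2\ell$, $\ell\le20R_*$ and $\rho R_*^5=1$, this proves \eqref{eq:lines}. The same argument applies if the term with $\omega$ is omitted.

By \eqref{eq:gprime}, \eqref{eq:D1} and \eqref{eq:D2}, the rescaled metric $g'$ has the form above, and so does $\phi^*g$, without the term with $\omega$. The distance function of $\phi^*g$ is $d_g(\phi(\cdot),\phi(\cdot))$. By \eqref{eq:D3} and \eqref{eq:lines}, the integral of $\rho^{-2}E(\rho z)(\tau,\tau)$ over any segment in $B_{10R_*}$ is therefore bounded.

Let $\tilde V(z):=\rho^{-3}V(\rho z)$, regarded as a one-form, and define
\[ \mathcal E:=2\sym D\tilde V-2\omega H-D\omega\otimes D\omega . \]
Our hypotheses give $|Q|\le C\rho^3$ and $|\Gamma V|+|w|\,|h-H|\le C\rho^3R_*\log(1/\rho)$. Hence \eqref{eq:basic} implies
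\begin{equation}\label{eq:calE}
 \rho^{-2}L(\rho z)=\mathcal E+D\omega\otimes D\omega+O(R_*^{-1}),\qquad \rho^{-2}E(\rho z)=\mathcal E+O(R_*^{-1}).
\end{equation}
We conclude that $|\int_{[z,z']}\mathcal E(\tau,\tau)|\le C$ for all segments in $B_{10R_*}$. By an integration by parts, for every line with direction $\tau$,
\begin{equation}\label{eq:xray}
 \Bigl|\int_{\rm line}\chi\,\mathcal E(\tau,\tau)\Bigr|\le C\qquad\text{if }\operatorname{supp}\chi\subset B_{4R}\text{ and }|D\chi|\le C/R .
\end{equation}

\emph{Step 2: The Monge--Amp\`ere defect is weakly small.}
Let $\sigma:=\det D^2u-\det H$, so that $\inc\mathcal E=2\sigma$ by \eqref{eq:inc}. Take $\chi$ as in \eqref{eq:xray} with $\chi=1$ on $B_{3R}$. For fixed $\tau$, the line integral in \eqref{eq:xray} is a bounded function of the position of the line, supported in an interval of length $8R$. Its Fourier transform is the restriction of $\widehat{\chi\mathcal E}(\tau,\tau)$ to $\tau^\perp$. We use Plancherel's theorem and integrate over $\tau$. This gives
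\[ \int_{\R^2}\bigl|\widehat{\chi\mathcal E}(\xi)(\xi^\perp,\xi^\perp)\bigr|^2|\xi|^{-5}\,d\xi\le CR . \]
The Fourier transform of $\inc(\chi\mathcal E)$ is $-\widehat{\chi\mathcal E}(\xi)(\xi^\perp,\xi^\perp)$. Therefore
\begin{equation}\label{eq:weak}
 \Bigl|\int\sigma\psi\Bigr|\le CR^{1/2}\|\psi\|_{\dot H^{5/2}}\qquad\text{for all }\psi\in C_c^\infty(B_{3R}).
\end{equation}

\emph{Step 3: Energy estimate.}
Let $\bar\omega:=\omega-\omega(0)$. By \eqref{eq:D2}, $|\bar\omega|\le C(1+\log R)$ on $B_{3R}$. The matrix field $A:=\frac12\cof(D^2u+H)$ is divergence free and satisfies $A\ge c\,\Id$ and $A:D^2\omega=-\sigma$. Since $u$ is convex and $|Du|\le CR$ on $B_{3R}$, we have
\[ \int_{B_{3R}}(|A|+|\sigma|)\le CR^2 . \]
Let $\zeta\ge0$ be a smooth cutoff at scale $R$, supported in $B_{2R}$ and equal to one on $B_R$. Testing the identity $A:D^2(\bar\omega^2/2)=AD\omega\cdot D\omega-\bar\omega\sigma$ with $\zeta$ yields
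\[ c\int_{B_R}|D\omega|^2\le\int\zeta\bar\omega\sigma+\frac12\int\bar\omega^2A:D^2\zeta\le\int\zeta\bar\omega\sigma+C(1+\log R)^2 . \]
The function $\zeta\bar\omega$ has a bounded Lipschitz constant. Its mollification $\psi$ at scale $s\le1$ satisfies $|\psi-\zeta\bar\omega|\le Cs$ and $\|\psi\|_{\dot H^{5/2}}\le Cs^{-3/2}R$. By \eqref{eq:weak},
\[ \Bigl|\int\zeta\bar\omega\sigma\Bigr|\le CsR^2+Cs^{-3/2}R^{3/2}. \]
With $s=R^{-1/5}$ we arrive at
\begin{equation}\label{eq:morrey}
 \int_{B_R}|D\omega|^2\le CR^{9/5}.
\end{equation}

\emph{Step 4: Conclusion.}
Fix three pairwise non-parallel unit vectors $\tau_i$. In the variable $z$, and including the metric factors, the test field can be written as $\sum_i\chi_i\,\tau_i\otimes\tau_i$, with $\chi_i$ supported in $B_R$ and $|\chi_i|+R|D\chi_i|\le C$. By \eqref{eq:xray} and Fubini's theorem, $|\int\chi_i\,\mathcal E(\tau_i,\tau_i)|\le CR$. Together with \eqref{eq:calE} and \eqref{eq:morrey} this gives
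\[ \Bigl|\int_S\langle L,\Theta\rangle\Bigr|\le C\rho^4\bigl(R+R^{9/5}+R^2R_*^{-1}\bigr)\le C\rho^4R^{9/5}, \]
as asserted.
\end{proof}

\section{Optimality of the estimates}\label{sec:sharp}

We finally show that the rates are attained, even if in Theorem~\ref{th:main} one only asks for the Hausdorff distance.

\begin{proposition}\label{prop:sharp}
For every ovaloid $S$ and $p\in(1,\infty)$ there is $c>0$ with the following property. For all small $\eps>0$ there are closed convex surfaces $S'$ and homeomorphisms $f:S'\to S$ of each of the following three kinds, the inequalities being valid for all rigid motions $I$.
\begin{enumerate}
\item[(i)] The hypothesis of Theorem~\ref{th:main}(i) holds and $d_H(I(S'),S)\ge c\,\eps^{2/3}$.
\item[(ii)] The hypothesis of Theorem~\ref{th:main}(ii) holds and $d_H(I(S'),S)\ge c\,\eps\log(1/\eps)$.
\item[(iii)] One has $d_H(S,S')\le\delta_0$ and $\|\dist(df,SO(S',S))\|_{L^p}\le\eps$, and both terms on the left of \eqref{eq:Lp} are at least $c\,\eps$.
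\end{enumerate}
\end{proposition}
\begin{proof}
For (i) and (iii) we cut off a cap of height $t^2$ and let $f$ be the restriction of $\pi$. By \eqref{eq:graph} and \eqref{eq:gprime}, $g'-g$ is of order $t^2$ and is supported in a ball of radius $Ct$. A shortest curve for either metric has length at most $Ct$ inside this ball. Hence distances change by at most $Ct^3$, and the $L^p$ norm of the strain is at most $Ct^{2+2/p}$.

The surface $I(S')$ contains a flat disc of radius $ct$. If $d_0$ is the signed distance to $S$, then $e^{d_0}-1$ has a uniformly positive definite Hessian near $S$. Therefore the mean of $|d_0|$ over the disc is at least $ct^2$. Moreover, $\nu'$ is constant on the flat face, while the mean oscillation of $\nu\circ f$ there is of order $t$. This proves (i) and (iii), with $\eps$ comparable to $t^3$ and to $t^{2+2/p}$, respectively.

For (ii) let $x_0,x_1\in S$ realize the Euclidean diameter of $S$, and set
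\[ \Psi(x):=x+t\lambda(x)\nu(x_0),\qquad\lambda(x):=-\log(|x-x_0|^2+At). \]
If $A$ is large and $t$ is small, then $\Psi$ is close to the identity in $C^2$, and $S':=\Psi(S)$ is an ovaloid. On $S$ we have $|\nu(x_0)\cdot dx|\le C|x-x_0|$ and $|d\lambda|\le C(|x-x_0|+t^{1/2})^{-1}$. Hence $\Psi$ changes the metric by $O(t)$, and $f:=\Psi^{-1}$ is admissible with $\eps=Ct$. On the other hand, $\nu(x_0)$ points in the direction of $x_0-x_1$. The diameter of $S'$ therefore exceeds that of $S$ by at least $t\log(1/t)-Ct$, which proves (ii).
\end{proof}

\end{document}
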